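\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\nul}{nullity}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The barrier estimate and minimal Heegaard surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a topological estimate for families of surfaces that do not cross a stable minimal surface. It forces Morse theory to produce minimal surfaces crossing all of the stable ones. With no assumption on the metric, we deduce that i) every closed orientable Riemannian three-manifold contains minimal Heegaard surfaces of arbitrarily large genus, ii) these can be chosen to intersect every closed minimal surface, and iii) in an irreducible non-Haken manifold every Heegaard surface has a stabilization isotopic to a minimal surface. In dimensions four to six, we show that every closed Riemannian manifold contains a connected embedded minimal hypersurface that meets all the others and carries the fundamental group.
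\end{abstract}
\maketitle

\section{Introduction}
Stable minimal surfaces are the main obstruction to controlling the topology of the surfaces produced by min-max theory. A closed orientable three-manifold with positive Ricci curvature has no two-sided stable surfaces. In such a manifold any two closed minimal surfaces intersect \cite{F}, and every two-sided embedded one is a Heegaard surface, meaning that it divides the manifold into two handlebodies \cite{La}, \cite{MSY}. In a general manifold the stable surfaces behave like walls. A min-max limit can fall apart into components lying between the walls, and each component then sees only a piece of the ambient topology.

We show here that some minimal surfaces must pass through all of the walls at once. The reason is a bound that we call the barrier estimate, whose idea is as follows. Let $\lambda$ be the cohomology class on the space of separating surfaces which obstructs a continuous choice of side. On the surfaces of area at most $b$ one has $\lambda^p\neq0$ with $p$ of order $b^3$. Now consider only those which avoid some stable minimal surface. Stable surfaces have bounded curvature, so such a surface avoids a graph in one of finitely many fixed cylinders. Color its two sides, and take a longest stack of avoided graphs with alternating colors. The length of the stack is at most $Cb$, and once the length is fixed, the color of the bottom graph singles out a side. Thus $\lambda^k=0$ on these surfaces already for $k$ of order $b$. Since mean curvature flow preserves disjointness from a minimal surface, the critical points that avoid a wall, together with everything that flows out of them, should not be able to account for $\lambda^p$.

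To turn this into a proof we need a continuous flow, and we use the parabolic Allen--Cahn equation. For this equation the invariance just described fails, because two layers approaching a stable surface from opposite sides annihilate each other. We show that a new barrier always appears before the old one is lost.

Our main application is the following.

\begin{theorem}\label{main}
Every closed orientable Riemannian three-manifold contains embedded minimal Heegaard surfaces of arbitrarily large genus.
\end{theorem}

\begin{remark}
Ketover--Marques--Neves \cite{KMN} proved that in positive Ricci curvature a Heegaard surface of least genus is isotopic to a minimal surface. For general metrics, Ketover--Liokumovich--Song \cite{KLS} proved the conjecture of Pitts--Rubinstein that a strongly irreducible Heegaard surface is either isotopic to a minimal surface or obtained by adding a tube to the double cover of a one-sided minimal surface. Many manifolds, such as all non-trivial connected sums, have no strongly irreducible splitting. To our knowledge the existence of even one minimal Heegaard surface was not known in general, nor for all hyperbolic manifolds.
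\end{remark}

More precisely, we prove:

\begin{theorem}\label{quant}
Let $M$ be a closed orientable Riemannian three-manifold. There are constants $C$ and $p_0$ so that for every integer $p\geq p_0$ there is an embedded minimal Heegaard surface $\Sigma_p\subset M$ with the following properties:
\begin{enumerate}
\item $\Sigma_p$ intersects every closed immersed minimal surface in $M$;
\item $\genus(\Sigma_p)\geq p/C$ and $|\Sigma_p|\leq Cp^{1/3}$;
\item $\ind(\Sigma_p)\leq p\leq\ind(\Sigma_p)+\nul(\Sigma_p)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Yau's conjecture that $M$ contains infinitely many minimal surfaces was proved by Song \cite{So}, building on Marques--Neves \cite{MN1}. We do not use that theorem. Song's method deals with stable surfaces by confining the construction to a region bounded by them. For generic metrics one has minimal surfaces of every index, possibly disconnected (\cite{CM1}, \cite{MN2}, \cite{Z}), connected ones of large area \cite{CM2}, and doublings of large genus \cite{ChS}. These results give no control on the complement of the surface.
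\end{remark}

Together with a finiteness theorem of T. Li, Theorem \ref{main} gives:

\begin{corollary}\label{nonhaken}
Let $M$ be a closed orientable irreducible non-Haken three-manifold with any Riemannian metric. Every Heegaard surface of $M$ has infinitely many stabilizations that are isotopic to minimal surfaces.
\end{corollary}

We first prove Theorem \ref{quant} for generic metrics, with uniform constants. In passing to a limit, the surfaces might collapse with multiplicity onto a degenerate stable surface. We exclude this by using the catenoid estimate of \cite{KMN} in the opposite direction. A neck between two sheets at distance $h$ costs an area of order $h^2$, up to a logarithm. In \cite{KMN} this cost is beaten by the gain of order $h^2$ available near an unstable surface. Near a stable surface the gain is at most of order $h^3$, which cannot pay for a neck.

In higher dimensions we obtain a Lefschetz-type theorem:

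\begin{theorem}\label{higher}
Every closed Riemannian manifold $M^{n+1}$ with $3\leq n+1\leq6$ contains a connected closed embedded minimal hypersurface $\Sigma$ which intersects every closed embedded minimal hypersurface, and for which $\pi_1(\Sigma)\to\pi_1(M)$ is onto. In particular, the universal cover of $M$ contains a connected properly embedded minimal hypersurface invariant under all deck transformations.
\end{theorem}

\begin{remark}
Several ingredients have precedents. Critical point theory relative to a flow-invariant set is a standard way of finding sign-changing solutions of elliptic equations (see \cite{Ba}). Linear growth is played against the sublinear growth of the widths in \cite{MN1} and \cite{So}. Allen--Cahn flow lines between minimal surfaces were studied by Chen--Gaspar \cite{CG}.
\end{remark}

Section 2 contains the barrier estimate. Section 3 applies it to prove Theorems \ref{main} and \ref{quant} and Corollary \ref{nonhaken}. Theorem \ref{higher} is proved in Section 4.

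\section{Barrier estimate}
Let $W(u)=\frac14(1-u^2)^2$ and $h_0=\int_{-1}^1\sqrt{2W}$. The Allen--Cahn energy is
\[
E_\epsilon(u)=\frac1{h_0}\int\Big(\frac\epsilon2|\nabla u|^2+\frac{W(u)}\epsilon\Big),\qquad 0<\epsilon\leq1.
\]
Homology and cohomology have $\mathbb Z_2$ coefficients. A set $Y$ of non-zero functions is \emph{symmetric} if $Y=-Y$. In that case $\lambda\in H^1(Y/\pm)$ denotes the class of the double cover $Y\to Y/\pm$.

\subsection{Barrier estimate in a cylinder}
Let $D$ be the closed unit ball of $\mathbb R^n$ and let $Q=D\times[-1,1]$, with the Euclidean metric. A \emph{barrier} for $u\in C^0(Q)$ is the graph of a continuous function $D\to[-1,1]$ on which $|u|>1/2$.

\begin{proposition}\label{cylinder}
There is $C=C(n)$ with the following property. For all $\epsilon$ and all $b\geq1$, the functions $u\in C^1(Q)$ that have a barrier and satisfy $E_\epsilon(u)\leq b$ can be covered by at most $Cb$ sets of the form $O\cup(-O)$, where $O\subset C^0(Q)$ is open and $O\cap(-O)=\emptyset$.
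\end{proposition}

\begin{proof}
The function $u$ has a constant sign on each barrier. Two barriers of opposite signs are disjoint, so one lies strictly below the other. Call a \emph{stack} a sequence of barriers, ordered from bottom to top, whose signs alternate. On each vertical segment between consecutive barriers of a stack we have
\[
\int\Big(\frac\epsilon2|\nabla u|^2+\frac{W(u)}\epsilon\Big)\geq\int_{-1/2}^{1/2}\sqrt{2W}.
\]
Integrating over $D$, we see that the maximal length $k(u)$ of a stack satisfies $1\leq k(u)\leq Cb$.

All stacks of length $k(u)$ begin with the same sign $s(u)$. Indeed, if two of them began with opposite signs, the lower of the two bottom barriers could be added to the other stack. Clearly $k(-u)=k(u)$ and $s(-u)=-s(u)$.

Let $A_j$ be the set of our functions with $k(u)=j$ and $s(u)=+$. A stack for $u$ is also a stack for every function $C^0$-close to $u$. Hence $A_j$ is disjoint from the closure of $-A_j$. For each non-empty $A_j$ we can therefore take
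\[
O_j=\{v\in C^0(Q):\dist(v,A_j)<\dist(v,-A_j)\}.\qedhere
\]
\end{proof}

\subsection{Barrier estimate in a Riemannian manifold}
From now on $M^{n+1}$ is closed and connected, and $2\leq n\leq5$. Unless we say otherwise, a \emph{minimal hypersurface} is non-empty, smooth, closed and embedded, but it may be disconnected. Its area is denoted by $|\Sigma|$.

For a connected minimal hypersurface $S$, let $\mu(S)$ be the lowest eigenvalue of
\[
-\Delta_S-|A|^2-\Ric(\nu,\nu)
\]
acting on functions on $S$. We call $S$ \emph{stable} if $\mu(S)\geq0$, and \emph{strictly stable} if $\mu(S)>0$. When $S$ is one-sided these terms thus refer to its two-sided cover. We say that a minimal hypersurface $\Sigma$ is \emph{blocked by $S$} if $S$ is connected and stable, and $S$ is either disjoint from $\Sigma$ or a component of $\Sigma$. If there is no such $S$, then $\Sigma$ is \emph{unblocked}.

Let $X=W^{1,2n+2}(M)\subset C^0(M)$ and $X^b_\epsilon=\{u\in X:E_\epsilon(u)<b\}$. For fixed $b$ and small $\epsilon$ we have $0\notin X^b_\epsilon$. The equation
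\begin{equation}\label{pac}
\partial_tu=\Delta u-\epsilon^{-2}W'(u)
\end{equation}
defines a continuous odd semiflow $\phi_t$ on $X$ (see \cite{He}). The energy decreases strictly along non-constant orbits. Comparison with the ODE $v'=\epsilon^{-2}(v-v^3)$ gives $|\phi_t(u)|\leq2$ for all $u$ and all $t\geq1$. By parabolic estimates, orbits are precompact.

\begin{theorem}[Barrier estimate]\label{barrier}
Given a metric $g_0$ on $M$, there are a $C^\infty$-neighborhood $\mathcal U$ of $g_0$ and a constant $C_0$ so that the following holds for all $g\in\mathcal U$ and $b\geq1$. To each connected strictly stable minimal hypersurface $S$ of $(M,g)$ one can assign a compact set $G_S\subset M$ such that:
\begin{enumerate}
\item a minimal hypersurface of area at most $b$ that is blocked by $S$ is disjoint from $G_S$.
\end{enumerate}
Given finitely many such hypersurfaces $S_1,\dots,S_l$, let $\mathcal O_\epsilon$ be the open symmetric set of all $u\in X_\epsilon^b$ for which there are $i\leq l$ and $T\geq3$ with
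\[
|\phi_t(u)|>1/2\ \text{ on }G_{S_i}\quad\text{for all }t\in[T-1,T+1].
\]
Then for all sufficiently small $\epsilon$:
\begin{enumerate}
\setcounter{enumi}{1}
\item if $u\in X_\epsilon^b$ and $\phi_t(u)\to e$ as $t\to\infty$, then $u\in\mathcal O_\epsilon$ if and only if $e\in\mathcal O_\epsilon$;
\item if $Y\subset\mathcal O_\epsilon$ is compact and symmetric, then $\lambda^k=0$ on $Y/\pm$ for all $k\geq C_0b$.
\end{enumerate}
\end{theorem}

\begin{remark}
How small $\epsilon$ must be depends on all of the data. What matters is that $C_0$ depends only on $g_0$. In particular it is independent of the number and the areas of the $S_i$.
\end{remark}

\subsection{Tubular neighborhoods}\label{tubes}
Let $S$ be a connected minimal hypersurface. Let $\psi>0$ be the eigenfunction for $\mu(S)$ with $\max\psi=1$, and let $\tilde S$ be the unit normal bundle of $S$. For small $z_0$ the map
\begin{equation}\label{fermi}
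F:T_S=\tilde S\times(-z_0,z_0)\to M,\qquad F(\nu_x,z)=\exp_x(z\psi(x)\nu_x),
\end{equation}
is a double cover of a neighborhood of $S$. It maps $\{z>0\}$ diffeomorphically onto that neighborhood minus $S$. We give $T_S$ the pulled-back metric.

The level sets of $z$ have mean curvature $\mu(S)z\psi+O(z^2)$. After shrinking $z_0$, the mean curvature vectors of the levels $z\neq0$ therefore point strictly toward $S$ if $\mu(S)>0$, and strictly away from $S$ if $\mu(S)<0$.

\begin{lemma}\label{gap}
Let $S$ be strictly stable and $b>0$. There is $\delta_0\in(0,z_0)$ with the following property. If $V$ is a stationary integral $n$-varifold in $T_S$ with mass at most $b$ and support in $\{z\geq0\}$, then its support is disjoint from $\{0<z<\delta_0\}$.
\end{lemma}

\begin{proof}
We first treat a single $V$. If its support meets a component of $\{z=0\}$, it contains that component, by the strong maximum principle of Solomon--White \cite{SW}. The density of $V$ is at least one on its support, so subtracting the component leaves a stationary integral varifold. After finitely many subtractions the support is disjoint from the compact set $\{z=0\}$. Thus the support of $V$ misses $\{0<z<2\rho\}$ for some $\rho=\rho(V)\in(0,z_0/2)$.

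Suppose now that there are such varifolds $V_j$ whose supports contain points at heights $z_j\downarrow0$. By Allard's compactness theorem a subsequence converges to a varifold $V$ of the same kind. By the monotonicity formula the supports converge locally in the Hausdorff sense. So for large $j$ the support of $V_j$ misses $\{z=\rho\}$, where $\rho=\rho(V)$. The part of $V_j$ in $\{z<\rho\}$ is then stationary with compact support, and $z$ attains a positive maximum on this support. This contradicts the maximum principle, since the mean curvature vector of that level points strictly toward $S$.
\end{proof}

\subsection{Proof of the barrier estimate (Theorem \ref{barrier})}
We begin with the choice of $\mathcal U$. For $n\leq5$, every complete two-sided stable minimal immersed hypersurface in $\mathbb R^{n+1}$ is flat. This is proved in \cite{FS}, \cite{CL}, \cite{CLMS} and \cite{Ma} for $n=2,3,4$ and $5$ respectively. Rescaling at a point of maximal curvature then shows that there are $\mathcal U$ and $\kappa$ such that $|A|\leq\kappa$ on every stable minimal hypersurface of every $g\in\mathcal U$. We shrink $\mathcal U$ so that its metrics are $C^1$-close to $g_0$ and their energies $E_\epsilon$ are within a factor $2$ of that of $g_0$.

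A closed hypersurface with $|A|\leq\kappa+1$ contains, around each of its points, a graph of definite size and small slope over the tangent plane. The bundle of tangent hyperplanes of $M$ is compact. Hence there are smooth embeddings $\Psi_1,\dots,\Psi_N:Q\to M$, depending only on $g_0$, with this property:
\begin{equation}\label{graphs}
\begin{gathered}
\text{for $g\in\mathcal U$, each closed hypersurface with $|A|\leq\kappa+1$ contains}\\
\text{the image under some $\Psi_a$ of a continuous graph over $D$.}
\end{gathered}
\end{equation}

Now fix $g$, $b$ and a strictly stable $S$, and let $\delta_0$ be as in Lemma \ref{gap}. Mean curvature flow of graphs over $\{z=0\}$ is a quasilinear parabolic equation, and zero is a linearly stable equilibrium. So we can choose $\delta<\delta_0/4$ such that the flow starting from $\{z=\delta\}$ exists for all time, stays graphical with $|A|\leq\kappa+1$, and converges to $\{z=0\}$. It stays in $\{z>0\}$ by the maximum principle, and so it projects to an embedded flow $\Gamma_t$ in $M$. We set
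\[
G_S=F(\{\delta/2\leq z\leq2\delta\}).
\]

If $\Sigma$ is blocked by $S$ and $|\Sigma|\leq b$, we can apply Lemma \ref{gap} to $F^{-1}(\Sigma)\cap\{z>0\}$. This proves (1).

For (2) and (3) we need the convergence of \eqref{pac} to mean curvature flow. It is due to Ilmanen \cite{I1}, to Soner \cite{Son} for general initial data, and to Tonegawa \cite{T} for integrality. For Riemannian manifolds see \cite{PP} and \cite[Section 2]{CG}.

\begin{theorem}\label{brakke}
Let $u_j$ solve \eqref{pac} on $M\times(t_0,\infty)$ with $\epsilon=\epsilon_j\to0$, $|u_j|\leq2$ and energy at most $b$. After passing to a subsequence, the energy measures of $u_j(\cdot,t)$ converge for all $t>t_0$ to an integral Brakke flow $\{m_t\}$. Moreover $|u_j|\to1$ locally uniformly outside the spacetime support of this flow.
\end{theorem}

We also use two standard facts about integral Brakke flows \cite{I2}. If the support is initially disjoint from a smooth closed mean curvature flow, it remains so. A sequence of such flows with bounded mass has a convergent subsequence, and limits of points in the spacetime supports lie in the spacetime support of the limit.

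The next lemma says that the barrier is renewed.

\begin{lemma}\label{renew}
There is $\epsilon_0=\epsilon_0(g,S,b)>0$ so that the following holds for $\epsilon<\epsilon_0$. Let $u$ solve \eqref{pac} on $M\times[-3,\infty)$ with energy at most $b$, and suppose that $|u|>1/2$ on $G_S\times[-1,1]$. Then there is $T\geq1$ such that $|u|>3/4$ on
\[
K_T=\big(G_S\times[T-1,T+1]\big)\cup\{(x,t):x\in\Gamma_t,\ 0\leq t\leq T\}.
\]
\end{lemma}

\begin{proof}
Suppose that $u_j$ are counterexamples with $\epsilon_j\to0$. We have $|u_j|\leq2$ for $t\geq-2$. Let $\{m_t\}_{t>-2}$ be a limit given by Theorem \ref{brakke}, and let $\mathcal M$ be its spacetime support. It is enough to find $T\geq1$ with $\mathcal M\cap K_T=\emptyset$, since then $|u_j|\to1$ uniformly on $K_T$.

On $G_S\times[-1,1]$ the function $v=1-|u_j|$ satisfies
\[
\partial_tv-\Delta v=-\epsilon_j^{-2}|u_j|(1+|u_j|)\,v,\qquad |u_j|(1+|u_j|)\geq3/4.
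\]
By the maximum principle and interior estimates, $v$ and $\nabla v$ are $O(e^{-c/\epsilon_j})$ on compact subsets of the interior. Thus $\mathcal M$ misses the interior of $G_S\times[-1,1]$, which contains $\Gamma_0\times\{0\}$. It follows that $\mathcal M$ misses $\Gamma_t\times\{t\}$ for all $t\geq0$.

It remains to show that $\mathcal M$ misses $G_S\times\{t\}$ for all large $t$. Suppose instead that $(x_i,t_i)\in\mathcal M$, with $x_i\in G_S$ and $t_i\to\infty$. Lift $m_t$ to $T_S$, and let $m_t'$ be the part that lies above the lift of $\Gamma_t$ to $\{z>0\}$. Because $\mathcal M$ misses the track of $\Gamma_t$, the family $\{m_t'\}_{t\geq0}$ is itself an integral Brakke flow in $T_S$. It is supported in $\{z>0\}$ and has mass at most $b$. For large $i$ its spacetime support contains a lift of $(x_i,t_i)$, since $\Gamma_t$ converges to $S$.

A subsequence of the translates $\{m'_{t_i+t}\}$ converges to an integral Brakke flow $\{m''_t\}_{t\in\mathbb R}$ in $T_S$, supported in $\{z\geq0\}$. Its spacetime support contains a point with $\delta/2\leq z\leq2\delta$. Brakke's inequality on the closed manifold $M$ gives
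\[
\int_0^\infty\!\!\int|H|^2\,dm_t\,dt\leq b.
\]
By Fatou's lemma and Allard's compactness theorem, $m_t''$ is therefore the weight of a stationary integral varifold for almost every $t$. Lemma \ref{gap} shows that $m_t''$ vanishes on $\{0<z<\delta_0\}$ for almost every $t$, and hence for every $t$ by Brakke's inequality. This is a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{barrier}. Take $\epsilon<\epsilon_0(g,S_i,b)$ for all $i\leq l$. Let $u\in\mathcal O_\epsilon$, with $i$ and $T$ as in the definition. The conclusion of Lemma \ref{renew} contains its hypothesis at a time that is later by at least $1$, so the lemma can be applied repeatedly. This has two consequences:
\begin{enumerate}
\item[(a)] $|\phi_t(u)|>3/4$ on $G_{S_i}$ along a sequence of times tending to infinity;
\item[(b)] for every $t\geq T$, we have $|\phi_t(u)|>3/4$ on some closed hypersurface with $|A|\leq\kappa+1$.
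\end{enumerate}

If $\phi_t(u)\to e$, then (a) gives $|e|\geq3/4$ on $G_{S_i}$, so that $e\in\mathcal O_\epsilon$. Conversely, if $e\in\mathcal O_\epsilon$, then $|e|>1/2$ on one of the compact sets $G_{S_i}$, and the same is eventually true along any orbit converging to $e$. This proves (2).

Let $Y\subset\mathcal O_\epsilon$ be compact and symmetric. By compactness there is one time $t$ at which (b) holds for all $u\in Y$. By \eqref{graphs}, for each $u\in Y$ one of the functions $\phi_t(u)\circ\Psi_a$ has a barrier. These functions have Euclidean energy at most $Cb$, where $C$ depends only on $g_0$. Pull back the sets of Proposition \ref{cylinder} by the $N$ odd continuous maps $u\mapsto\phi_t(u)\circ\Psi_a$. We obtain a cover of $Y/\pm$ by at most $C_0b$ open sets, over each of which the double cover is trivial. A class that vanishes on each of $k$ open sets covering a space has zero $k$-th power. This proves (3).\qed

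\section{Applications of the barrier estimate}
We first collect the results we need about critical points of $E_\epsilon$. Fix a metric $g_0$, and let $\mathcal U$ and $C_0$ be as in Theorem \ref{barrier}.

Gaspar--Guaraco \cite[Theorem 3.2]{GG} proved that for each $p$ and all small $\epsilon$ there is a compact symmetric subset of $H^1(M)\setminus\{0\}$ on which $\lambda^p\neq0$ and on which the energy for $g_0$ is at most $C(g_0)p^{1/(n+1)}$. Truncating at $\pm1$ and applying the heat semigroup for a short time gives an odd continuous map from this set to $X$, which raises the energy as little as we like. So there is $C_1=C_1(g_0)\geq1$ such that for $g\in\mathcal U$ and small $\epsilon$,
\begin{equation}\label{sweep}
\lambda^p\neq0\ \text{ on }X_\epsilon^{b_p}/\pm,\qquad\text{where }b_p=C_1p^{1/(n+1)}.
\end{equation}
We fix $p_0\geq2$ so that
\begin{equation}\label{p0}
p\geq C_0b_p\quad\text{for all }p\geq p_0.
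\end{equation}

A metric is \emph{bumpy} if no closed immersed minimal hypersurface has a non-zero Jacobi field. Such metrics form a residual set \cite{W3}, and their stable minimal hypersurfaces are strictly stable.

\begin{theorem}\label{limit}
Let $u_j\not\equiv\pm1$ be critical points of $E_{\epsilon_j}$ on $(M,g)$, with $\epsilon_j\to0$, energy at most $b$ and Morse index $p$. After passing to a subsequence:
\begin{enumerate}
\item \textup{(\cite{HT}, \cite{TW}, \cite{Gu}, \cite{Ga})} there is a minimal hypersurface $\Sigma$ with $|\Sigma|\leq b$ and $\ind(\Sigma)\leq p$, which is the support of the limit of the energy measures, and $|u_j|\to1$ locally uniformly on $M\setminus\Sigma$;
\item \textup{(\cite[Theorems 4.1 and 5.11]{CM1})} if $n=2$ and $g$ is bumpy, then $\Sigma$ is two-sided, occurs with multiplicity one, and has index $p$.
\end{enumerate}
\end{theorem}

\subsection{Unblocked minimal hypersurfaces}
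The following is the classical argument of \cite{F}, \cite{La} and \cite{MSY}, in the form that we need.

\begin{lemma}\label{topology}
An unblocked minimal hypersurface $\Sigma$ is connected and meets every closed immersed minimal hypersurface. The map $\pi_1(\Sigma)\to\pi_1(M)$ is onto. If $n=2$, $M$ is orientable and $\Sigma$ is two-sided, then $\Sigma$ is a Heegaard surface.
\end{lemma}

\begin{proof}
We use three facts about a compact connected strictly mean convex domain $\Omega\subset M$.

(i) \emph{If a connected cover $\hat\Omega$ of $\Omega$ has a compact boundary component $P$ and some other boundary component, then its interior contains a stable minimal hypersurface.} To see this, attach exterior collars to $\hat\Omega$. Minimize perimeter among the sets that contain the collar of $P$ and miss the other collars. A minimizer exists by local compactness and lower semicontinuity. Its boundary is non-empty and has area at most $|P|$. By strict mean convexity it lies in the interior of $\hat\Omega$, so it is smooth, two-sided and stable. It is compact by the monotonicity formula.

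(ii) \emph{If the interior of $\Omega$ contains a closed immersed minimal hypersurface, then it contains an embedded one.} Indeed, the level set flow of $\Omega$ contains the immersed hypersurface for all time. By White \cite[Theorem 11.1]{W1} its boundary converges to an embedded minimal hypersurface.

(iii) \emph{If $\Omega$ is an orientable three-manifold containing no minimal surface, then it is a handlebody} \cite[Theorem 1 and Section 8]{MSY}.

Let $\Sigma'$ be either $\Sigma$, or the union of $\Sigma$ with a minimal hypersurface disjoint from it. No component of $\Sigma'$ is stable, since it would block $\Sigma$. By Section \ref{tubes}, removing thin tubular neighborhoods of the components leaves a union of strictly mean convex domains. If $\Sigma'$ were disconnected, one of these domains would have disconnected boundary, because $M$ is connected. By (i) it would contain a hypersurface blocking $\Sigma$. Hence $\Sigma$ is connected and meets every minimal hypersurface.

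Let $\Omega$ be a component of the complement of a thin tubular neighborhood of $\Sigma$. By (ii) its interior contains no closed immersed minimal hypersurface. The neighborhood can be arbitrarily thin, so $\Sigma$ meets all of these. By (i), $\partial\Omega$ is connected.

Consider the cover of $\Omega$ that corresponds to the image of $\pi_1(\partial\Omega)$. It has a boundary component which projects homeomorphically onto $\partial\Omega$. If the cover were non-trivial it would have another boundary component, and projecting the hypersurface given by (i) would produce a closed immersed minimal hypersurface inside $\Omega$. So $\pi_1(\partial\Omega)\to\pi_1(\Omega)$ is onto. By van Kampen's theorem, so is $\pi_1(\Sigma)\to\pi_1(M)$.

If $\Sigma$ is two-sided there are exactly two domains $\Omega$, since each has connected boundary. The last assertion now follows from (iii).
\end{proof}

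\subsection{Generic metrics}
We call a metric \emph{generic} if it is bumpy and if, for each $\epsilon\in\{1,\frac12,\frac13,\dots\}$, all non-zero critical points of $E_\epsilon$ are nondegenerate. The next lemma is of a well-known type (compare \cite{Sm}).

\begin{lemma}\label{generic}
Generic metrics are dense in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Fix $\epsilon$ and $\eta>0$. Critical points satisfy $|u|\leq1$. By elliptic estimates, the condition that all critical points with $\max|u|\geq\eta$ be nondegenerate is open in the $C^k$ topology on metrics, for each $k\geq3$. By Baire's theorem it suffices to show that this condition is dense for each $k$. By the Sard--Smale theorem it suffices to show that the map $(u,g)\mapsto\Delta_gu-\epsilon^{-2}W'(u)\in C^{0,\alpha}$, with $u\in C^{2,\alpha}\setminus\{0\}$, has zero as a regular value.

At $u=\pm1$ the derivative in $u$ is invertible. At a non-constant solution, an element $v$ of the cokernel solves the linearized equation, and for all symmetric tensors $h$ it satisfies
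\[
\int_M-h(\nabla u,\nabla v)+\tfrac12(\operatorname{tr}h)\big(\langle\nabla u,\nabla v\rangle+\epsilon^{-2}W'(u)v\big)=0.
\]
Thus $du\otimes dv+dv\otimes du=(\langle\nabla u,\nabla v\rangle+\epsilon^{-2}W'(u)v)\,g$. The left side has rank at most two, so both sides vanish, and $W'(u)v=0$. Hence $v$ vanishes on an open set, and $v=0$ by unique continuation.
\end{proof}

\begin{proposition}\label{genericcase}
Let $g\in\mathcal U$ be generic and $p\geq p_0$. Then $(M,g)$ contains an unblocked minimal hypersurface $\Sigma$ with $|\Sigma|\leq b_p$ and $\ind(\Sigma)\leq p$. If $n=2$, then $\Sigma$ is two-sided and has index $p$.
\end{proposition}

\begin{proof}
Put $b=b_p$. The connected stable minimal hypersurfaces are strictly stable and hence isolated. We list them as $S_1,S_2,\dots$, where the list may be finite or empty. Fix a finite initial part $S_1,\dots,S_l$ of the list. Let $\epsilon$ be the reciprocal of an integer, so small that Theorem \ref{barrier} and \eqref{sweep} apply.

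\medskip\noindent
\emph{Claim: $E_\epsilon$ has a critical point of index $p$ in $X_\epsilon^b\setminus\mathcal O_\epsilon$.}
\medskip

The critical points with energy at most $b$ form a compact set and are nondegenerate. So there are finitely many, and every orbit in $X^b_\epsilon$ converges to one of them. Let $e\in X_\epsilon^b$ be a critical point of index $k$. The stable manifold theorem \cite[Theorem 5.2.1]{He} gives a small $\rho>0$ and arbitrarily small open neighborhoods $U$ of $e$ with the following property. Let $U^s$ be the set of points of $U$ whose orbits stay within distance $\rho$ of $e$. These orbits converge to $e$ uniformly, and $(U,U^s)$ is homeomorphic to $(B\times\mathbb R^k,B\times\{0\})$, where $B$ is a ball in a Banach space.

If $U$ is small, then
\begin{equation}\label{drop}
\text{every orbit starting in $U\setminus U^s$ reaches an energy below $E_\epsilon(e)$.}
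\end{equation}
Indeed, suppose that $v_i\to e$ and that the orbit of $v_i$ first reaches distance $\rho$ from $e$ at time $t_i$. Then $t_i\to\infty$. The orbits translated by $t_i$ subconverge to a solution $v(t)$, $t\leq0$, which stays in the closed $\rho$-ball and has $v(0)\neq e$. Since $e$ is the only critical point in this ball, $v(t)\to e$ as $t\to-\infty$. Hence $E_\epsilon(v(0))<E_\epsilon(e)$, and \eqref{drop} follows.

Let $\pm e_1,\dots,\pm e_r$ be the critical points in $X_\epsilon^b\setminus\mathcal O_\epsilon$, in order of non-decreasing energy. Let $Z_i\subset X_\epsilon^b/\pm$ consist of the classes of points whose orbits converge either to a point of $\mathcal O_\epsilon$ or to one of $\pm e_1,\dots,\pm e_i$. Then $Z_r=X_\epsilon^b/\pm$, and $Z_0=\mathcal O_\epsilon/\pm$ by Theorem \ref{barrier}(2). Each $Z_i$ is invariant under the flow, and it is open by \eqref{drop} and the openness of $\mathcal O_\epsilon$.

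Let $U$ be a small neighborhood of $e_i$ as above, viewed as a subset of $Z_i$. By \eqref{drop} we have $U\cap Z_{i-1}=U\setminus U^s$. The support of a relative cycle of $(Z_i,Z_{i-1})$ meets $Z_i\setminus Z_{i-1}$ in a compact set, and the flow carries this set into $U$. So the cycle is homologous to a relative cycle of $(U\cup Z_{i-1},Z_{i-1})$. By excision, $H_p(U,U\setminus U^s)\to H_p(Z_i,Z_{i-1})$ is onto. Therefore $H_p(Z_i,Z_{i-1})=0$ unless $e_i$ has index $p$.

If the claim were false, the exact sequences of the triples would give $H_p(Z_r,Z_0)=0$. Then $H_p(Z_0)\to H_p(Z_r)$ would be onto. By \eqref{sweep} there would be a cycle in $\mathcal O_\epsilon/\pm$ on which $\lambda^p$ is non-zero. Its support is compact, so this contradicts Theorem \ref{barrier}(3) and \eqref{p0}. The claim is proved.

The critical point $u$ given by the claim satisfies $\min_{G_{S_i}}|u|\leq1/2$ for each $i\leq l$. Let the initial parts exhaust the list while $\epsilon\to0$, and let $\Sigma$ be the limit given by Theorem \ref{limit}. Then $\Sigma$ meets every $G_{S_i}$. By Theorem \ref{barrier}(1), it is unblocked. The remaining assertions are part of Theorem \ref{limit}.
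\end{proof}

\subsection{Necks near a stable surface}
In this subsection $n=2$. We show that a minimal surface of bounded area and index which is very close to a stable surface cannot cross it. Wang--Zhou \cite{WZ} proved a related non-existence result near a particular degenerate stable sphere, by another method. The covering by scales that we use is in the spirit of \cite{CKM}.

\begin{proposition}\label{neck}
Let $g_j\to g_0$ smoothly. Let $S_j$ be connected stable $g_j$-minimal surfaces converging smoothly, with multiplicity one, to $S$. Let $\Sigma_j$ be connected two-sided $g_j$-minimal surfaces with uniformly bounded area and index, converging to $S$ in the Hausdorff distance. Then for large $j$, either $\Sigma_j=S_j$ or $\Sigma_j\cap S_j=\emptyset$.
\end{proposition}

\begin{proof}
Constants in this proof are independent of $j$. We use the coordinates \eqref{fermi} for $S_j$, in which $z_0$, $\min\psi$ and the derivatives of $\psi$ are controlled uniformly. Write $\mu=\mu(S_j)\in[0,C]$. Suppose that $\Sigma_j\neq S_j$. Let $\Lambda$ be a component of the preimage of $\Sigma_j$ in $T_{S_j}$, and let $h=\max_\Lambda|z|$. Then $h>0$, and $h\to0$ as $j\to\infty$. We will prove that
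\begin{equation}\label{osc}
\osc_\Lambda z\leq Ch^{3/2}|\log h|.
\end{equation}
For large $j$ the right side is less than $h$. So $z$ has no zero on $\Lambda$, and the proposition follows because $\Lambda$ covers $\Sigma_j$.

We first bound the energy of $z$. Let $d=z\psi$ be the signed distance to $\{z=0\}$, and let $q=|A_{S_j}|^2+\Ric(\nu,\nu)$. We extend $\psi$ and $q$ to be constant on normal geodesics. Below, $\nabla$, $\dv$ and $\Delta$ are taken on $\Lambda$. As $\Lambda$ is minimal, $\Delta f$ is the trace of the ambient Hessian of $f$ over $T\Lambda$.

The ambient Laplacian of $d$ is $-qd+O(d^2)$, and $\Hess d$ annihilates the ambient gradient of $d$. The angle between $T\Lambda$ and the level sets of $d$ is $O(|\nabla d|)$. Hence
\[
\Delta d=-qd+O(d^2+|\nabla d|^2),\qquad
\Delta\psi=-(q+\mu)\psi+O(|d|+|\nabla d|).
\]
Since $|\nabla d|\leq C(|z|+|\nabla z|)$, it follows that
\begin{equation}\label{zeq}
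\dv(\psi^2\nabla z)=\psi\Delta d-d\Delta\psi=\mu\psi^2z+O(z^2+|\nabla z|^2).
\end{equation}
Multiplying by $z$ and integrating, we get
\[
\int_\Lambda\psi^2(|\nabla z|^2+\mu z^2)\leq Ch\int_\Lambda(z^2+|\nabla z|^2).
\]
For small $h$ the last term can be absorbed. Because $\mu\geq0$, both $\int_\Lambda|\nabla z|^2$ and $\mu\int_\Lambda z^2$ are at most $Ch^3$. We have $|\nabla z|\leq C$, so \eqref{zeq} also gives $|\Delta z|\leq C(|\nabla z|+\mu|z|+z^2)$. Altogether,
\begin{equation}\label{energy}
\int_\Lambda|\nabla z|^2+|\Delta z|^2\leq Ch^3.
\end{equation}

Next we cover $\Lambda$ by discs. Fix a small $r_0>0$ and let $r_i=2^{-i}r_0$. Let $I$ be the first index with $r_I\leq h^2$, so that $I\leq C|\log h|$. Let $P_i\subset\Lambda$ be the preimage of the set of $x\in\Sigma_j$ for which $\Sigma_j\cap B_{r_i}(x)$ is unstable. The number of disjoint unstable balls is at most the index. So $P_i$ is contained in at most $C$ ambient balls of radius $2r_i$. Set $P_{-1}=\Lambda$.

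By Schoen's curvature estimate \cite{Sc}, there is $c>0$ such that the intrinsic disc of radius $2cr_i$ about any point of $\Lambda\setminus P_i$ is a graph with bounded geometry at scale $r_i$. The area ratios of $\Lambda$ are bounded, by the monotonicity formula. Taking a maximal $cr_i$-separated subset in the intrinsic distance, we see that $P_{i-1}\setminus P_i$ is covered by at most $C$ discs $D_{cr_i}$ centered in it. On each of them the interior $W^{2,2}$ estimate, the Poincar\'e inequality and the two-dimensional Sobolev embedding give
\[
\osc_{D_{cr_i}}z\leq C\big(\|\nabla z\|_{L^2(D_{2cr_i})}+r_i\|\Delta z\|_{L^2(D_{2cr_i})}\big)\leq Ch^{3/2},
\]
where we used \eqref{energy}. On each of the balls covering $P_I$ the oscillation of $z$ is at most $Ch^2$.

Thus $z(\Lambda)$ is covered by at most $C|\log h|$ intervals of length $Ch^{3/2}$. Since $\Lambda$ is connected, $z(\Lambda)$ is an interval, and \eqref{osc} follows.
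\end{proof}

\subsection{Minimal Heegaard surfaces for arbitrary metrics}
We now choose the generic approximations so that the minimal hypersurfaces of $g_0$ survive in them. The conformal perturbation is as in \cite[Lemma 4]{MNS}. The next proposition holds for $2\leq n\leq5$.

\begin{proposition}\label{approx}
Let $p\geq p_0$. There are generic metrics $g_j\to g_0$, and hypersurfaces $\Sigma_j$ as in Proposition \ref{genericcase} for $g_j$, with the following properties. The $\Sigma_j$ converge in the Hausdorff distance to a connected $g_0$-minimal hypersurface $\Sigma$ that meets every $g_0$-minimal hypersurface. Moreover:
\begin{enumerate}
\item if $\Sigma$ is not stable, then $\Sigma_j\to\Sigma$ smoothly with multiplicity one;
\item if $\Sigma$ is stable, then there are connected stable $g_j$-minimal hypersurfaces $S_j\to\Sigma$, smoothly with multiplicity one.
\end{enumerate}
\end{proposition}

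\begin{proof}
Let $\Gamma^1,\Gamma^2,\dots$ be distinct and form a countable dense subset, in the smooth topology, of the set of connected $g_0$-minimal hypersurfaces. Let $\rho_l\geq0$ be a smooth function that vanishes exactly on $\Gamma^l$ and equals $\dist(\cdot,\Gamma^l)^2$ near it. Given $j$, set $\varphi=\prod_{l\leq j}\rho_l$ and consider the metrics $e^{2s\varphi}g_0$ for $s>0$.

For $l\leq j$, both $\varphi$ and $\nabla\varphi$ vanish on $\Gamma^l$. So $\Gamma^l$ remains minimal, and its second variation along a normal field $\xi$ increases by
\[
2ns\int_{\Gamma^l}|\xi|^2\prod_{l'\leq j,\ l'\neq l}\rho_{l'}.
\]
By unique continuation the product is positive on a dense open subset of $\Gamma^l$. Hence every eigenvalue increases strictly, both on normal fields and on functions. For small $s>0$, each $\Gamma^l$ with $l\leq j$ is therefore nondegenerate, and it is strictly stable if it was stable.

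By the implicit function theorem and Lemma \ref{generic}, we obtain generic metrics $g_j\to g_0$ with the following property. For each $l$ there are $g_j$-minimal hypersurfaces $\Gamma^l_j$, $j\geq l$, which converge smoothly to $\Gamma^l$ and are stable if $\Gamma^l$ is stable.

Let $\Sigma_j$ be given by Proposition \ref{genericcase}. These hypersurfaces are connected by Lemma \ref{topology}, and they have bounded area and index. By Sharp's compactness theorem \cite[Theorems 2.3 and A.6]{Sh}, a subsequence converges in the Hausdorff distance to a connected $g_0$-minimal hypersurface $\Sigma$. The convergence is smooth, with some multiplicity $m$, away from finitely many points, and it is smooth everywhere if $m=1$. Each $\Sigma_j$ meets $\Gamma_j^l$ for $l\leq j$. So $\Sigma$ meets every $\Gamma^l$, and by density it meets every minimal hypersurface.

If $m\geq2$, the normalized distance between the two outermost sheets converges to a positive solution of the Jacobi equation on $\Sigma$ minus a finite set. Points have zero capacity, so $\Sigma$ is stable. This proves (1).

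Suppose that $\Sigma$ is stable. To prove (2) it is enough to show that $\Sigma$ is one of the $\Gamma^l$. If it is not, then it is a smooth limit of minimal hypersurfaces different from itself. Written as normal graphs and normalized, these subconverge smoothly to a non-zero Jacobi field. By stability, this field lifts to a first eigenfunction on the two-sided cover, so it vanishes nowhere. The approximating hypersurfaces are then eventually disjoint from $\Sigma$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{quant}]
Let $g_0$ be the given metric, and let $p\geq p_0$. Take $\Sigma_j$ and $\Sigma$ from Proposition \ref{approx}. If $\Sigma$ were stable, Proposition \ref{neck} would show that $\Sigma_j$ is blocked by $S_j$ for large $j$. So $\Sigma$ is not stable, and $\Sigma_j\to\Sigma$ smoothly with multiplicity one. In particular $\Sigma$ is two-sided and $|\Sigma|\leq C_1p^{1/3}$. The eigenvalues of the Jacobi operators converge, which gives (3).

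The surface $\Sigma$ is connected, is not stable, and meets every minimal surface. So it is unblocked. By Lemma \ref{topology} it is a Heegaard surface and satisfies (1).

Finally, Ejiri--Micallef \cite[Theorem 4.3]{EM} proved that a closed orientable minimal surface in $M$ satisfies
\[
\ind(\Sigma)+\nul(\Sigma)\leq C(M,g_0)\big(|\Sigma|+\genus(\Sigma)\big).
\]
Hence $\genus(\Sigma)\geq p/C-C_1p^{1/3}$. This gives (2) after enlarging $p_0$ and $C$.
\end{proof}

\begin{remark}
Combined with a recent estimate of Caniato \cite{Ca}, which bounds the genus linearly by index plus area, Theorem \ref{quant} shows that $\genus(\Sigma_p)$ is comparable to $p$. Our method does not prescribe the genus exactly.
\end{remark}

\begin{proof}[Proof of Corollary \ref{nonhaken}]
By T. Li \cite{Li}, $M$ has only finitely many irreducible Heegaard splittings up to isotopy. Since $M$ is irreducible, every splitting is obtained from one of these by stabilizing. By the Reidemeister--Singer theorem they have a common stabilization. So in each sufficiently large genus there is only one isotopy class of Heegaard surfaces. The corollary now follows from Theorem \ref{main}.
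\end{proof}

\section{Higher dimensional case}
Without Proposition \ref{neck} the approximating hypersurfaces may collapse. The two properties in Theorem \ref{higher} survive a collapse.

\begin{proof}[Proof of Theorem \ref{higher}]
Apply Proposition \ref{approx} with $p=p_0$. The limit $\Sigma$ is connected and meets every minimal hypersurface. For large $j$, the hypersurface $\Sigma_j$ lies in a tubular neighborhood $N$ of $\Sigma$. By Lemma \ref{topology}, the composition
\[
\pi_1(\Sigma_j)\to\pi_1(N)\to\pi_1(M)
\]
is onto. Since $N$ deformation retracts onto $\Sigma$, the map $\pi_1(\Sigma)\to\pi_1(M)$ is onto as well. It follows that the preimage of $\Sigma$ in the universal cover of $M$ is connected. This preimage is properly embedded, minimal, and invariant under the deck group.
\end{proof}

\begin{remark}
The restriction $n\leq5$, rather than $n\leq6$, was used only to bound the curvature of stable minimal hypersurfaces independently of their area. Theorem \ref{higher} holds in dimension seven whenever such a bound holds uniformly near the given metric. For $n\geq3$ our argument gives one hypersurface, and we do not prove that there are infinitely many.
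\end{remark}

\end{document}
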